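\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{\textbf{Remarks}}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\HH}{\mathbb{R}^2_+}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{The Lamb dipole is not asymptotically stable}
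\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q31, 76B47, 37K55}
\keywords{Lamb dipole, Euler equations, asymptotic stability, breathers, invariant tori}

\begin{abstract}
The Lamb dipole is an orbitally stable traveling wave of the two-dimensional Euler equations. We prove that it is not asymptotically stable, even locally and in the sense of distributions, under small perturbations in any Sobolev space $W^{\alpha,p}$, $p<\infty$, that contains it. Every neighborhood of the dipole contains breathers. These are Lipschitz, compactly supported vorticities, non-negative in the upper half plane, which travel with the speed of the dipole and change their shape periodically. Their vorticity gradient is carried by a Cantor family of invariant tori of positive measure. We construct the tori together with the velocity that they generate, by averaging the small divisors over the family.
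\end{abstract}

\maketitle

\section{Introduction}

\subsection{Asymptotic stability}

A planar ideal flow whose vorticity is odd in $x_2$ is governed by the equations
\begin{equation}\label{euler}
\partial_t\zeta+v\cdot\nabla\zeta=0,\qquad v=\nabla^\perp G\zeta\qquad\text{in }\HH=\{x_2>0\},
\end{equation}
where $\nabla^\perp=(\partial_2,-\partial_1)$ and $G$ is the Dirichlet Green operator of $-\Delta$ in $\HH$. For $\lambda,W>0$, the \emph{Lamb dipole} (Chaplygin--Lamb dipole) is the solution $\omega_L(x-Wte_1)$ with $\omega_L=\lambda\max\{\Psi_L,0\}$ and, in polar coordinates,
\begin{equation}\label{lamb}
\Psi_L=G\omega_L-Wx_2=
\begin{cases}
C_LJ_1(\lambda^{1/2}r)\sin\vartheta,& r\le a,\\
-W(r-a^2/r)\sin\vartheta,& r>a.
\end{cases}
\end{equation}
Here $c_0$ is the first positive zero of the Bessel function $J_1$, $a=c_0\lambda^{-1/2}$, and $C_L=-2W/(\lambda^{1/2}J_0(c_0))$.

Abe and Choi \cite{AC} proved that this solution is orbitally stable among non-negative vorticities. Their theorem has since been freed from the finite mass condition \cite{ACJ}, made quantitative \cite{LSZ}, and extended to several dipoles \cite{AJY} and to sign-changing perturbations \cite{ACJQ}. The linearized equations are studied in \cite{LSZ}, \cite{NV}.

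These results keep a perturbed solution near the dipole, but do not say where it goes. Abe and Choi raised the question of \emph{asymptotic stability} \cite[Section 1.2]{AC}: does a perturbed dipole approach some traveling wave as $t\to\infty$? Small perturbations can shed long filaments and have unbounded vorticity gradient \cite{CJ}, \cite{JYZ}, so the natural convergence to ask for is local and weak. Local convergence holds for solitons of the gKdV equations in the energy space \cite{MM}. Weak convergence is the form taken by inviscid damping near the Couette flow \cite{BM}.

We show that the answer is negative. We call a solution of \eqref{euler} a \emph{breather} of speed $W$ and period $T$ if
\[
\zeta(x,t)=\omega(x-Wte_1,t),\qquad \omega(x,t+T)=\omega(x,t),\qquad \partial_t\omega\not\equiv0,
\]
where $\omega$ is non-negative, Lipschitz in $(x,t)$, and supported for all $t$ in a fixed compact subset of $\HH$. The period need not be minimal. Throughout the paper we fix arbitrary exponents
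\begin{equation}\label{range}
1\le p<\infty,\quad 0\le\alpha<1+\frac1p,\qquad\text{and set}\quad \|\cdot\|_*=\|\cdot\|_{L^\infty(\HH)}+\|\cdot\|_{W^{\alpha,p}(\HH)}.
\end{equation}

\begin{thm}\label{main}
Let $0<\lambda,W,T<\infty$. For every $\varepsilon>0$ there exists a breather of speed $W$ and period $T$ such that
\[
\|\omega(t)-\omega_L\|_*\le\varepsilon,\qquad \mathrm{spt}\,\omega(t)\subset B(0,a+\varepsilon)\qquad\text{for all }t\in\mathbb{R}.
\]
For no choice of $y(t)\in\partial\HH$ does $\zeta(\cdot+y(t),t)$ converge in $\mathcal{D}'(\HH)$ to a non-zero limit as $t\to\infty$. In particular, the Lamb dipole is not asymptotically stable.
\end{thm}

\begin{rems}
(i) Since $\nabla\omega_L$ jumps across $r=a$, the range \eqref{range} is exactly the one in which $\omega_L\in W^{\alpha,p}$. It includes $H^\alpha$ for all $\alpha<3/2$ and, by embedding, all H\"older spaces of exponent less than one.

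\noindent
(ii) The initial data satisfy the symmetry, sign and mass assumptions of \cite{AC}. Their vorticity is bounded, so the breather is the unique Yudovich solution.

\noindent
(iii) The theorem makes no assertion about generic perturbations, or about differences $\zeta(0)-\omega_L$ which are small in a space of functions smoother than $\omega_L$ itself.
\end{rems}

\subsection{Invariant tori}

The construction applies to a general class of traveling waves. By a \emph{vortex pair} of speed $W>0$ we mean a couple $(F,\Psi)$ such that $F$ is Lipschitz, non-decreasing and zero on $(-\infty,0]$, $\Psi$ is even in $x_1$, $F(\Psi)\not\equiv0$ has bounded support, and
\[
\Psi=G[F(\Psi)]-Wx_2 .
\]
The pair is \emph{non-degenerate} if $\phi=G[F'(\Psi)\phi]$ has no bounded solution $\phi\ne0$ which is even in $x_1$. Suppose that $\Psi$ has only one critical point in $\{\Psi>0\}$. As $\Psi$ is superharmonic, $\{\Psi=h\}$ is then a simple closed curve for $0<h<\max\Psi$. Fluid particles go around this curve with period and frequency
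\[
\Pi(h)=\oint_{\Psi=h}\frac{\mathrm{d}l}{|\nabla\Psi|},\qquad \Omega(h)=\frac{2\pi}{\Pi(h)} .
\]
We call a non-degenerate vortex pair \emph{admissible} if $\Psi$ has only one critical point in $\{\Psi>0\}$, $F'$ has bounded variation, and $F'$ is supported in a compact subinterval of $(0,\max\Psi)$ on which $\Pi'<0$.

\begin{thm}\label{general}
Let $(F_0,\Psi_0)$ be an admissible vortex pair of speed $W$. For all $T,\varepsilon>0$ there exists a breather of speed $W$ and period $T$ such that $\|\omega(t)-F_0(\Psi_0)\|_*\le\varepsilon$ and $\mathrm{spt}\,\omega(t)\subset\{\Psi_0>0\}$ for all $t$.
\end{thm}

The Lamb dipole is not admissible, because its vorticity is not constant near the center of the vortex or near the separatrix. Theorem \ref{main} follows from Theorem \ref{general} and the next result.

\begin{thm}\label{trunc}
For every $\varepsilon>0$ there exists an admissible vortex pair $(F,\Psi)$ of speed $W$ such that $\|F(\Psi)-\omega_L\|_*\le\varepsilon$ and $\{\Psi>0\}\subset B(0,a+\varepsilon)$.
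\end{thm}

The closest earlier results are of two kinds. Lin and Zeng constructed non-decaying solutions near the Couette flow in $H^\alpha$, $\alpha<3/2$ \cite{LZ1}, and near homogeneous plasmas in $W^{\alpha,p}$, $\alpha<1+1/p$ \cite{LZ2}. See also \cite{CL}. These solutions are steady in a suitable frame, which is possible because the background is invariant under translation along the streamlines. A vortex pair has no such symmetry, and its oscillations lead to small divisors.

Oscillations with small divisors have been constructed for vortex patches, near Kirchhoff ellipses \cite{BHM}, for leapfrogging vortices \cite{HHM}, and near translating pairs of patches \cite{FHM}. There the unknowns are finitely many curves and the linearized problem has discrete spectrum. Time-dependent recurrent solutions with continuous vorticity have been obtained by gluing radial flows \cite{CF}, \cite{EPT}, but a vortex pair offers no such structure.

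For a continuous vortex pair, an oscillation of frequency $\nu$ resonates with all streamlines on which $n\Omega+\ell\nu=0$ for some non-zero integers $n,\ell$. These streamlines are dense. We make the vorticity constant near each of them, so that it is a Lipschitz devil's staircase. Profiles of this kind were envisaged by Grad \cite{Grad} for the pressure of toroidal plasmas. See \cite{BL} for an existence theorem with finitely many steps and \cite{KH} for a study of fractal profiles. We are not aware of an earlier construction of time-periodic Euler flows of this type.

\medskip

The proof of Theorem \ref{general} runs as follows. We label the level curves of the vorticity by their frequency $s$ and look for
\[
\omega(t)=\int m(s)1_{D_s(t)}\dd s ,
\]
where the bounded density $m$ is supported on frequencies which are Diophantine with respect to $\nu$. Each curve $\partial D_s(t)$ has to sweep out an invariant torus of the velocity generated by all the curves together. The response of one torus to a variation of the stream function loses derivatives, through the divisors $ns+\ell\nu$. The stream function, however, only sees an integral of these responses, and
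\begin{equation}\label{heur}
\int\frac{m(s)\dd s}{|ns+\ell\nu|}\le C\,\frac{\log(2+|n|)}{|n|}.
\end{equation}
As a result, the linearized problem reduces to a compact perturbation of the Laplacian, and the Nash--Moser theorem applies with no exclusion of parameters. The gain in \eqref{heur} is of the same nature as in velocity averaging \cite{GLPS}.

For large $\nu$ the reduced operator is coercive on time-dependent functions. Following the idea of Lin and Zeng, we create a neutral mode by changing $m$ in a thin layer next to one resonant streamline. Breathers bifurcate from this mode as in the argument of Crandall and Rabinowitz \cite{CR}.

\medskip

In Section 2 we construct steady vortex pairs with a staircase profile. In Section 3 we formulate the equation of the tori and solve its linearization. In Section 4 we prove Theorem \ref{general}. In Section 5 we study the period function of the Lamb dipole and prove Theorems \ref{trunc} and \ref{main}.

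\section{Vortex pairs with a staircase profile}

We show that a non-degenerate vortex pair persists when $F'$ is changed on a set of small measure. A fixed point argument then gives a pair whose vorticity is constant near its own resonant streamlines.

\subsection{Persistence}

We fix $\eta\in(0,1)$ with $(\alpha-1)p<\eta$ and set $Z=L^\infty\cap W^{\eta,1}$, in one or two variables. This space is an algebra, is preserved by bi-Lipschitz changes of variables, and contains $L^\infty\cap BV$. For intervals $I_j$ of length at most one,
\begin{equation}\label{union}
\|1_{\cup I_j}\|_{W^{\eta,1}}\le\sum_j\|1_{I_j}\|_{W^{\eta,1}}\le C\sum_j|I_j|^{1-\eta}.
\end{equation}

\begin{prop}\label{conv}
Let $\omega_j$ be supported in a fixed bounded set and converge uniformly to $\omega$. If $\nabla\omega_j$ is bounded in $Z$, then $\|\omega_j-\omega\|_*\to0$.
\end{prop}

\begin{proof}
We may assume that $\alpha>1$. By compactness of the embedding, $\nabla\omega_j\to\nabla\omega$ in $W^{(\alpha-1)p,1}$. The Gagliardo seminorms satisfy $[f]_{W^{\alpha-1,p}}^p\le(2\|f\|_\infty)^{p-1}[f]_{W^{(\alpha-1)p,1}}$, and the assertion follows.
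\end{proof}

\begin{lem}\label{persist}
Let $(F_0,\Psi_0)$ be a non-degenerate vortex pair with $\nabla\Psi_0\ne0$ a.e. If $F$ is Lipschitz and zero on $(-\infty,0]$, $0\le F'\le\|F_0'\|_\infty$, and $\|F'-F_0'\|_{L^1(\mathbb{R})}$ is small, then there exists a non-degenerate vortex pair $(F,\Psi_F)$ of the same speed. The difference $\phi=\Psi_F-\Psi_0$ is uniformly bounded in $C^{2,1/2}(\overline{\HH})$, depends continuously in $C^2$ on $F'-F_0'\in L^1$, and satisfies
\begin{equation}\label{pers}
\|\phi\|_{C^1}\le C\|(F-F_0)(\Psi_0)\|_{L^3},\qquad \|\phi\|_{L^\infty}\le C\|(F-F_0)(\Psi_0)\|_{L^{4/3}} .
\end{equation}
\end{lem}

\begin{proof}
Let $X$ be the space of functions with finite $C^1(\overline{\HH})$ norm which are even in $x_1$ and vanish on $\partial\HH$. We have $|\phi|\le\|\phi\|_Xx_2$, and $\Psi_0/x_2\to-W$ at infinity. Hence for small $\phi\in X$ the set $\{\Psi_0+\phi>0\}$ lies in a fixed half disc $D$. Set $U_0=F_0'(\Psi_0)$. We claim that
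\begin{equation}\label{claim}
\|F'(\Psi_0+\phi)-U_0\|_{L^3(D)}\to0\quad\text{as }\ \|\phi\|_X+\|F'-F_0'\|_{L^1}\to0 .
\end{equation}
Up to a set of arbitrarily small measure, $D$ is covered by finitely many squares on each of which a partial derivative of $\Psi_0$ is bounded away from zero. On these squares, $\|g(\Psi_0+\phi)\|_{L^1}\le C\|g\|_{L^1(\mathbb{R})}$ for all $g$ and all small $\phi$. Approximating $F_0'$ in $L^1_{\mathrm{loc}}$ by continuous functions, and using the uniform bound on $F'$, we obtain \eqref{claim}.

The operator $G:L^3(D)\to C^1(\overline{\HH})$ is compact. By the Fredholm alternative, $1-GU_0$ is invertible on $X$ and on even bounded functions. By \eqref{claim}, the map
\[
\phi\mapsto(1-GU_0)^{-1}G\big[F(\Psi_0+\phi)-F_0(\Psi_0)-U_0\phi\big]
\]
is a uniform contraction of a small ball in $X$. This gives $\phi$, its continuity in $X$, and the first estimate in \eqref{pers}. Moreover,
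\[
(1-GU)\phi=G[(F-F_0)(\Psi_0)],\qquad U=\int_0^1F'(\Psi_0+t\phi)\dd t .
\]
Both $U$ and $F'(\Psi_F)$ are close to $U_0$ in $L^3$. Since $G:L^{4/3}(D)\to L^\infty$ is bounded, the second estimate and the non-degeneracy follow. The odd extension of $F(\Psi_F)$ is uniformly Lipschitz, which gives the $C^{2,1/2}$ bound. Continuity in $C^2$ follows by interpolation.
\end{proof}

By the divergence theorem and the coarea formula,
\begin{equation}\label{dPi}
\Pi'(h)=\oint_{\Psi=h}\mathrm{div}\Big(\frac{\nabla\Psi}{|\nabla\Psi|^2}\Big)\frac{\mathrm{d}l}{|\nabla\Psi|}.
\end{equation}
Thus on a compact interval of regular values, $\Omega\in C^1$ depends continuously on $\Psi\in C^2$.

\subsection{Removing the resonances}

Until the end of Section 4, $(F_0,\Psi_0)$ is an admissible pair. Lemma \ref{persist} applies to it, since $\Psi_0$ is harmonic and non-constant outside the vortex. We choose $0<h_-<h_+<\max\Psi_0$ so that $\mathrm{spt}\,F_0'\subset(h_-,h_+)$ and $\Omega_0'>0$ on $[h_-,h_+]$.

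Fix $d\ge2$ with $(d+1)(1-\eta)>2$. For large $\nu\in(2\pi/T)\mathbb{N}$ and non-zero integers $\ell,n$ we set
\[
I_{\ell n}=\{s:\ |ns+\ell\nu|<|n|^{-d}\},\qquad \cC=\mathbb{R}\setminus\bigcup_{\ell,n\ne0}I_{\ell n}.
\]
If $I_{\ell n}$ meets a given bounded interval, then $|n|\ge c\nu$ and $|\ell|\le C|n|$. Summing over these pairs, we find
\begin{equation}\label{gaps}
\sum|I_{\ell n}|^{1-\eta}\le C\sum_{n\ge c\nu}n^{1-(d+1)(1-\eta)}\to0\quad\text{as }\nu\to\infty .
\end{equation}

\begin{lem}\label{cantor}
For large $\nu$ there exists a non-degenerate vortex pair $(F_1,\Psi_1)$ of speed $W$ whose frequency $\Omega_1$ satisfies
\[
F_1'(h)=F_0'(h)\,1_{\cC}(\Omega_1(h)).
\]
As $\nu\to\infty$, we have $\Psi_1-\Psi_0\to0$ in $C^2$, $\Omega_1\to\Omega_0$ in $C^1[h_-,h_+]$, and $\|F_1(\Psi_1)-F_0(\Psi_0)\|_*\to0$.
\end{lem}

\begin{proof}
Let $\mathcal{K}$ be a closed ball around $\Omega_0$ in $W^{1,\infty}(h_-,h_+)$, so small that $\Omega,\Omega'\ge c>0$ for $\Omega\in\mathcal{K}$. It is a compact convex subset of $C[h_-,h_+]$. For $\Omega\in\mathcal{K}$ define $F$ by $F(0)=0$ and $F'=F_0'1_\cC(\Omega)$. Since the functions in $\mathcal{K}$ are uniformly bi-Lipschitz, $\Omega\mapsto F'\in L^1$ is continuous for the uniform topology. By \eqref{gaps}, $\|F'-F_0'\|_{L^1}\to0$ as $\nu\to\infty$, uniformly on $\mathcal{K}$. By Lemma \ref{persist} and \eqref{dPi}, sending $\Omega$ to the frequency of $\Psi_F$ is a continuous map of $\mathcal{K}$ into itself for large $\nu$. Schauder's theorem gives a fixed point $\Omega_1$.

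By \eqref{union} and \eqref{gaps}, $F_1'$ is bounded in $Z$ uniformly in $\nu$. So is $F_1'(\Psi_1)\nabla\Psi_1$, because $\Psi_1$ is a local coordinate on its support. Proposition \ref{conv} gives the last assertion.
\end{proof}

Set $S=[s_-,s_+]=\Omega_1([h_-,h_+])$ and let $h(s)$ be the inverse of $\Omega_1$. The curve $\{\Psi_1=h(s)\}$ crosses the $x_2$-axis at two points. Let $K_1(\theta,s)$, $\theta\in\TT=\mathbb{R}/2\pi\ZZ$, be the position at time $\theta/s$ of the particle which starts from the upper one. We write $R(x_1,x_2)=(-x_1,x_2)$ and $x\wedge y=x_1y_2-x_2y_1$, so that $\nabla^\perp\phi\wedge y=\nabla\phi\cdot y$. Then
\begin{equation}\label{K1}
s\,\partial_\theta K_1=\nabla^\perp\Psi_1(K_1),\qquad K_1(-\theta,s)=RK_1(\theta,s),\qquad \partial_\theta K_1\wedge\partial_sK_1=h'(s)/s .
\end{equation}
The map $K_1$ is $C^1$. Its differential, the inverse of its Jacobian, and the function
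\[
m_1(s)=F_1'(h(s))h'(s)
\]
are bounded uniformly in $\nu$. The function $m_1\ge0$ vanishes outside $\cC$ and near $s_\pm$.

\begin{prop}\label{tang}
$K_1\in C^\infty(\TT;\Lip(S))^2$.
\end{prop}

\begin{proof}
In rotated coordinates $(y_1,y_2)$, the level curves of $\Psi_1$ are locally graphs $y_2=Y(y_1,h)$. The function $Y\in C^{2,1/2}$ solves the elliptic equation
\[
Y_h^2Y_{11}-2Y_1Y_hY_{1h}+(1+Y_1^2)Y_{hh}=F_1(h)Y_h^3,
\]
which is invariant under translation in $y_1$. Difference quotients and Schauder estimates give $\partial_{y_1}^jY\in C^{2,1/2}$ for all $j$. In the variables $(y_1,h)$ we have $\partial_\theta=(\Omega_1Y_h)^{-1}\partial_{y_1}$. Hence $\partial_\theta^jK_1\in C^1$ for all $j$.
\end{proof}

\section{The equation of invariant tori}

We write \eqref{euler} as an equation for a family of tori, smooth in the angles and Lipschitz in the frequency. We then reduce its linearization to a Fredholm equation for the stream function.

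\subsection{Formulation}

We use the terminology of Hamilton \cite{Ham} and his implicit function theorem with quadratic error.

\begin{thm}[{\cite[Part III, Theorem 3.3.1]{Ham}}]\label{NM}
Let $\cE(y,x)$ be a smooth tame map from an open subset of a product of two tame Fr\'echet spaces into a third one, with $\cE(y_0,x_0)=0$. Suppose that there are smooth tame maps $\mathcal{V}(y,x)f$, linear in $f$, and $\mathcal{Q}(y,x)\{f',f\}$, bilinear in $(f',f)$, such that near $(y_0,x_0)$,
\[
D_x\cE(y,x)\mathcal{V}(y,x)f=f+\mathcal{Q}(y,x)\{\cE(y,x),f\}.
\]
Then there is a smooth map $x(y)$, defined near $y_0$, with $x(y_0)=x_0$ and $\cE(y,x(y))=0$.
\end{thm}

We write $z=(\varphi,\theta)\in\TT^2$ and $f=\sum f_{\ell n}e^{i(\ell\varphi+n\theta)}$, and denote by $\overline f$ the mean over $\TT^2$. For a Banach space $Y$, the space $\cS(Y)=C^\infty(\TT^2;Y)$, graded by the $C^j$ norms, is tame by the Littlewood--Paley decomposition. Bounded bilinear maps and inversion, applied pointwise in $z$, are smooth tame by the Leibniz rule and interpolation.

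Let $\ell_*\ge0$ be an integer and let $\Sigma\subset S$ be a closed set such that
\begin{equation}\label{dio}
|ns+\ell\nu|\ge c(1+|n|)^{-d}\quad\text{for }s\in\Sigma,\quad (\ell,n)\in(\ell_*\ZZ\times\ZZ)\setminus\{0\},
\end{equation}
with some $c>0$. In this section all functions contain only the harmonics $\ell\in\ell_*\ZZ$. The steady problem corresponds to $\ell_*=0$ and $\Sigma=S$. We set
\[
L=\nu\partial_\varphi+s\partial_\theta .
\]
By \eqref{dio}, $(ns+\ell\nu)^{-1}$ has norm at most $C(1+|n|)^{2d+1}$ in $\Lip(\Sigma)$. Hence $L^{-1}$ is a tame linear map on the functions of mean zero in $\cS(Y)$, for $Y=L^2(\Sigma)$, $L^\infty(\Sigma)$ and $\Lip(\Sigma)$. We work in the spaces
\[
\cX=\{K\in\cS(\Lip(S))^2:\ K(-z)=RK(z)\},\qquad \cY=\{f\in\cS(\Lip(\Sigma))^2:\ f(-z)=-Rf(z)\}.
\]

Let $K\in\cX$ be close to $K_1$, and let $m\in L^\infty(S)$ be close to $m_1$ and vanish outside $\Sigma$. The curves $K(\varphi,\cdot,s)$ bound nested domains $D_s(\varphi)$, and $J=K_\theta\wedge K_s$ is bounded below by a positive constant. We define
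\begin{equation}\label{omega}
\omega=\int_Sm(s)1_{D_s(\varphi)}\dd s,\qquad u=\nabla^\perp(G\omega-Wx_2),\qquad E(K,m)=LK-u\circ K .
\end{equation}
Since $\omega\circ K=\int_{s_-}^sm$, the function $\omega$ is Lipschitz in $(\varphi,x)$ and $u$ is $C^1$ in $x$. If $E=0$ for $s\in\Sigma$, then $t\mapsto K(\nu t,\theta+st,s)$ is a trajectory of $u(\nu t,\cdot)$ for these $s$. The domains $D_s(\nu t)$, $s\in\Sigma$, are then transported by $u$, and $\omega$ with $\varphi=\nu t$ solves \eqref{euler} in the frame moving with speed $W$.

\subsection{The velocity}

We regard $\TT\times S$ as an annulus in the disc $\mathbb{D}$ with polar angle $\theta$ and radial coordinate $s_++1-s$, $s_--1<s\le s_++1$. We extend $K_1$ to a homeomorphism $P:\mathbb{D}\to\HH$ with $P(-\theta,s)=RP(\theta,s)$. We require that $P$, followed by a M\"obius map of $\HH$ onto a disc, be a smooth diffeomorphism up to the boundary on both components of the complement of the annulus. Such a map is obtained from conformal maps of the two components by interpolating the parametrizations of the boundary curves.

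We extend $K-K_1$ outside $S$ by its values at $s_\pm$ times a fixed cut-off function of $s$, and add the extension to $P$. For each $\varphi$ this gives a homeomorphism $P_K:\mathbb{D}\to\HH$. We write $\hat\phi=\phi\circ P_K^{-1}$ and, on the annulus,
\[
V[\phi]=(\nabla^\perp\hat\phi)\circ K .
\]
Let $\cH=L^2(\TT;H_0^1(\mathbb{D}))$, with the restriction $\ell\in\ell_*\ZZ$. We define $\cA:\cH\to\cH'$ and $\cM:L^\infty(S)\to\cH'$ by
\[
\langle\cA\phi,\chi\rangle=\frac1{4\pi^2}\int_\TT\int_{\HH}\nabla\hat\phi\cdot\nabla\hat\chi\dd x\dd\varphi,\qquad
\langle\cM\mu,\chi\rangle=\frac1{4\pi^2}\int_\TT\int_S\mu(s)\int_{D_s(\varphi)}\hat\chi\dd x\dd s\dd\varphi .
\]
A function $f$ on $\TT^2\times S$ acts on $\cH$ by $\langle f,\chi\rangle=\int_S\overline{f\chi}\dd s$. The Dirichlet integral is conformally invariant, so $\cA$ is an isomorphism, and $u\circ K=V[\cA^{-1}\cM m]-We_1$.

The group $\TT^2$ acts on $\cH$ and $\cH'$ by translation in $z$, and on operators by conjugation. We call a vector or an operator \emph{smooth} if its orbit is $C^\infty$ in norm, and we grade these objects by the $C^j$ norms of the orbit. Inversion of a smooth invertible operator, and application of a smooth operator to a smooth vector, are then smooth tame maps. In the polar frame, the coefficients of $\cA$ are bounded with all their derivatives in $z$, and they depend rationally on $DP_K$. Thus $K\mapsto\cA$ and $K\mapsto\cA^{-1}$ are smooth tame.

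\begin{prop}\label{vel}
{\rm(i)} For $q=2$ and $q=\infty$, the map $(K,f)\mapsto V[\cA^{-1}f]$, $f\in\cS(L^q(S))$, is smooth tame with values in $\cS(W^{1,q}(S))^2$.

\noindent
{\rm(ii)} The components of $u\circ K$ and $\nabla u\circ K$ are smooth tame functions of $(K,m)$ with values in $\cS(\Lip(S))$. In particular, $E$ restricted to $\Sigma$ is a smooth tame map into $\cY$.

\noindent
{\rm(iii)} With $\cD=L-\nabla u\circ K$, we have
\begin{equation}\label{DE}
D_KE\,k=\cD k+V\big[\cA^{-1}(m\,K_\theta\wedge k)\big],\qquad D_mE\,\mu=-V[\cA^{-1}\cM\mu].
\end{equation}
\end{prop}

\begin{proof}
By the above, $V=V[\cA^{-1}f]$ is smooth tame with values in $\cS(L^2(S))^2$. Pulling back the curl and the divergence of $\nabla^\perp\hat\phi$ gives
\[
\partial_s(V\cdot K_\theta)=\partial_\theta(V\cdot K_s)-f,\qquad \partial_s(V\wedge K_\theta)=\partial_\theta(V\wedge K_s).
\]
The right-hand sides lie in $\cS(L^2)$. Since $K_\theta$ is Lipschitz and does not vanish, the components of $V$ lie in $\cS(W^{1,2})\subset\cS(L^\infty)$. If $f\in\cS(L^\infty)$, the same identities now show that they lie in $\cS(W^{1,\infty})$. Each step is a composition of smooth tame maps, so (i) holds.

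The same argument applies to $u\circ K$, with $f=J\,\omega\circ K$ on the annulus. The matrix $\nabla u\circ K$ has trace zero, its antisymmetric part is given by $\omega\circ K=\int_{s_-}^sm$, and it maps $K_\theta$ to $\partial_\theta(u\circ K)$. It is therefore a rational function of these Lipschitz quantities with denominator $|K_\theta|^2$. This proves (ii).

When $K$ is replaced by $K+tk$, the difference quotients of $\omega$ are bounded in $L^\infty$. By the first variation of an integral over $D_s$, they converge in distributions to the push-forward of $-m\,K_\theta\wedge k\dd\theta\dd s$ under $K$. Hence the difference quotients of $u$ converge locally uniformly. Since $u$ is $C^1$, the first formula in \eqref{DE} follows. The second holds because $u$ is affine in $m$.
\end{proof}

\subsection{The linearized equation}

We use the moving frame of classical KAM theory, cf. \cite{LGJV}. Let $N$ be the vector orthogonal to $K_\theta$ with $K_\theta\wedge N=1$. We write
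\[
f=f^TK_\theta+f^NN,\qquad f^T=f\wedge N,\quad f^N=K_\theta\wedge f,\qquad\text{and}\quad \tau=(\cD N)^T.
\]
For $f\in\cY$, the function $f^T$ is even and $f^N$ is odd in $z$. For elements of $\cX$ the parities are reversed. The function $\tau\in\cS(\Lip(S))$ is even. We have $\cD K_\theta=E_\theta$. Since $\mathrm{div}\,u=0$, we also have $\cD K_\theta\wedge N+K_\theta\wedge\cD N=L(K_\theta\wedge N)=0$. Hence
\begin{equation}\label{frame}
\cD k=(Lk^T+\tau k^N)K_\theta+(Lk^N)N+\big\{k^TE_\theta-k^N(E_\theta)^TN\big\}.
\end{equation}
If $E=0$ on $\Sigma$, then $\partial_sE=0$ for a.e. $s\in\Sigma$, that is, $\cD K_s=-K_\theta$. By \eqref{frame}, $LJ=0$, so $J$ is independent of $z$, and
\begin{equation}\label{twist}
\overline\tau J=-1\quad\text{for a.e. }s\in\Sigma .
\end{equation}
For $(K_1,m_1)$ this holds on $S$. We may therefore assume that $\overline\tau\le-c<0$ on $S$ for all $(K,m)$ under consideration.

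The equations $Lk^N=f^N$ and $Lk^T+\tau k^N=f^T$, with $f^N$ odd, are solved on $\Sigma$ by
\begin{equation}\label{b}
k^N=b(f):=L^{-1}f^N+\overline\tau^{\,-1}\,\overline{\big(f^T-\tau L^{-1}f^N\big)},\qquad k^T=L^{-1}(f^T-\tau k^N),
\end{equation}
and they determine $k^N$ uniquely. We define $\cT\phi=\cA\phi+m\,b(V[\phi])$. Since $V[\phi]^N=-\partial_\theta\phi$ and $L^{-1}\partial_\theta$ is symmetric,
\begin{equation}\label{T}
\cT\phi=\cA\phi-B_m\phi+m\,\overline\tau^{\,-1}\,\overline{\big(V[\phi]^T+\phi\,L^{-1}\partial_\theta\tau\big)},\qquad B_m=mL^{-1}\partial_\theta .
\end{equation}
This operator preserves parity in $z$. If $E=0$ on $\Sigma$, then \eqref{DE}, \eqref{frame} and \eqref{b} give, for all $k\in\cX$,
\begin{equation}\label{intertw}
\cT\phi=-m\,b(D_KE\,k),\qquad\text{where }\ \phi=-\cA^{-1}(mk^N).
\end{equation}

The following averaging estimate shows that $\cT$ loses no derivatives.

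\begin{lem}\label{aver}
Let $\|\phi\|^2=\langle\cA\phi,\phi\rangle$. For any set $\Gamma$ of pairs $(\ell,n)$ with $n\ne0$ and any $\mu\in L^\infty(\Sigma)$,
\begin{equation}\label{av}
\sum_{(\ell,n)\in\Gamma}\int_\Sigma\Big|\frac{n\mu(s)}{ns+\ell\nu}\Big|\,|\phi_{\ell n}(s)|^2\dd s\le C_0\|\phi\|^2\sup_{(\ell,n)\in\Gamma}\int_\Sigma\frac{|\mu(s)|\dd s}{|ns+\ell\nu|},
\end{equation}
where $C_0$ is independent of $\nu$ and $\Sigma$. The operator $\cT:\cH\to\cH'$ is smooth, it is a smooth tame function of $(K,m)$, and $\cT-\cA$ is compact.
\end{lem}

\begin{proof}
The one-dimensional Sobolev inequality and the uniform bounds on $DK$ and $1/J$ give
\begin{equation}\label{trace}
\sum_{\ell,\,n\ne0}|n|\sup_S|\phi_{\ell n}|^2\le C\sum_{\ell,n}\int_S\big(|\phi_{\ell n}'|^2+n^2|\phi_{\ell n}|^2\big)\dd s\le C_0\|\phi\|^2,
\end{equation}
where the first sum runs over all $\ell$ and all non-zero $n$. This implies \eqref{av}. For $\gamma>0$ we have
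\begin{equation}\label{log}
\int_{S\cap\{|ns+\ell\nu|\ge\gamma\}}\frac{\mathrm{d}s}{|ns+\ell\nu|}\le\frac2{|n|}\log\Big(1+\frac{|n||S|}{\gamma}\Big).
\end{equation}
By \eqref{dio} and \eqref{log}, $\int_\Sigma|ns+\ell\nu|^{-1}\dd s$ tends to zero as $|n|\to\infty$, uniformly in $\ell$. It also tends to zero as $|\ell|\to\infty$ for fixed $n$. The operator $B_m$ multiplies $\phi_{\ell n}$ by $nm/(ns+\ell\nu)$. By \eqref{av} it is bounded by $C\|m\|_\infty$ and is the norm limit of its truncations to finitely many modes, which are compact. It commutes with translations.

The last term of \eqref{T} has the form $m\,\overline{(a_0\phi+a_1\phi_\theta+a_2\phi_s)}$, where $a_j\in\cS(L^\infty(\Sigma))$ are smooth tame functions of $(K,m)$. It maps $\cH$ boundedly into $L^2(S)$, which is compactly embedded in $\cH'$.
\end{proof}

\begin{lem}\label{inverse}
Suppose that $E(K_*,m_*)=0$ on $\Sigma$.

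\noindent
{\rm(i)} If $\phi\in\cH$ is even and $\cT\phi=0$ at $(K_*,m_*)$, there exists $k\in\cX$ with $D_KE\,k=0$ on $\Sigma$ and $\cA\phi=-m_*k^N$.

\noindent
{\rm(ii)} Let $r_j^*$ be finitely many elements of $\cY$. Suppose that at $(K_*,m_*)$ every even element of $\cH'$ belongs to $\mathrm{Ran}\,\cT+\mathrm{span}\{m_*b(r_j^*)\}$. Then for $(K,m,r_j)$ near $(K_*,m_*,r_j^*)$ there is a smooth tame family of linear maps $f\mapsto(k,\xi)$, with $f\in\cY$, $k\in\cX$ and $\xi_j\in\mathbb{R}$, such that on $\Sigma$,
\begin{equation}\label{approx}
D_KE\,k+\sum\xi_jr_j=f+\big\{k^TE_\theta-k^N(E_\theta)^TN\big\}.
\end{equation}
\end{lem}

\begin{proof}
We first show how to recover $k$ from a smooth even solution of
\begin{equation}\label{red}
\cT\phi=-m\,b(f),\qquad f\in\cY .
\end{equation}
Set $\beta=b(f+V[\phi])$, so that $\cA\phi=-m\beta$. Initially $\beta\in\cS(L^2(\Sigma))$. Proposition \ref{vel} (i) with $q=2$ gives $\beta\in\cS(L^\infty(\Sigma))$. With $q=\infty$ it then shows that $V[\phi]$ and $\beta$ are Lipschitz in $s$. We define $k$ on $\Sigma$ by \eqref{b} with $f+V[\phi]$ in place of $f$. We extend it to $S$ affinely in $s$ on the gaps of $\Sigma$, and constantly beyond the extreme points of $\Sigma$. All these operations are smooth tame. Since $mk^N=m\beta$, formulas \eqref{DE} and \eqref{frame} give \eqref{approx} with $\xi=0$.

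The compact operator $\cA-\cT$ at $(K_*,m_*)$ can be approximated in norm by a parity-preserving operator $\cF$ of finite rank which involves only finitely many Fourier modes. Then $\cR=(\cT+\cF)^{-1}$ exists near $(K_*,m_*)$ and is smooth tame. In (i), $\phi=\cR\cF\phi$ is smooth, and we apply the first step with $f=0$.

For (ii), set $w=-m\,b(f)$ and $w_j=-m\,b(r_j)$. By the first step, it suffices to solve $\cT\phi+\sum\xi_jw_j=w$. Let $Y$ be the even part of the range of $\cF$. The function $\phi=\cR(w+y-\sum\xi_jw_j)$, $y\in Y$, is a solution if and only if $y=\cF\phi$, that is,
\begin{equation}\label{fin}
y-\cF\cR\Big(y-\sum\xi_jw_j\Big)=\cF\cR w .
\end{equation}
Every even solution is of this form. At the base point, \eqref{fin} is solvable for all even $w\in\cH'$ by assumption, and $\cF\cR w$ ranges over $Y$. Hence the left-hand side, a linear map of $(y,\xi)$ between finite-dimensional spaces, is onto $Y$. It has a right inverse which depends smoothly on its matrix near the base point. This proves (ii).
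\end{proof}

\section{Bifurcation of breathers}

We apply Theorem \ref{NM} twice. The first application gives steady vortex pairs for all small changes of the density $m$. The second gives breathers which bifurcate from one of these pairs.

We now fix $\nu$. Let $\ell,n\ne0$ and let $\mu\in L^\infty(S)$ vanish on $I_{\ell n}$. If $|n|\le\nu/(2s_+)$, then $|ns+\ell\nu|\ge\nu/2$ on $S$. Otherwise we use \eqref{log} with $\gamma=|n|^{-d}$. In both cases,
\begin{equation}\label{small}
\int_S\frac{|\mu(s)|\dd s}{|ns+\ell\nu|}\le C_1\frac{\log\nu}{\nu}\|\mu\|_\infty ,
\end{equation}
with $C_1$ independent of $\nu$. We take $\nu$ so large that
\begin{equation}\label{nu}
C_0C_1\frac{\log\nu}\nu\|m_1\|_\infty\le\frac12,\qquad \|F_1(\Psi_1)-F_0(\Psi_0)\|_*\le\frac\varepsilon2,\qquad \{\Psi_1\ge h_-\}\subset\{\Psi_0>0\},
\end{equation}
and that $s_*=\nu/n_0$ lies in the interior of $S$ for some integer $n_0$. From here on, constants may depend on $\nu$.

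\subsection{A family of steady solutions}

The steady problem with prescribed density $m$ might be degenerate. We compensate for this by a finite-dimensional correction of $m$.

\begin{lem}\label{steady}
Let $\ell_*=0$ and $\Sigma=S$. There exist a finite-dimensional space $\cG\subset C^\infty(S)$ and a smooth map $\mu\mapsto(K(\mu),g(\mu))\in\cX\times\cG$, defined for small $\mu\in L^\infty(S)$ and equal to $(K_1,0)$ at $\mu=0$, such that
\[
E(K(\mu),m(\mu))=0,\qquad m(\mu)=(1+g(\mu))m_1+\mu .
\]
At each of these solutions, every even element of $\cH'$ is of the form $\cT\phi+m\,b(D_mE\,(gm_1))$ with $g\in\cG$.
\end{lem}

\begin{proof}
By \eqref{DE} and the definition of $\cT$,
\begin{equation}\label{modr}
m\,b(D_mE\,\mu)=\cM\mu-\cT\cA^{-1}\cM\mu .
\end{equation}
Consider the point $(K_1,m_1)$. Suppose that an even $\chi\in\cH$ annihilates $\mathrm{Ran}\,\cT$ and $\cM(gm_1)$ for all $g\in C^\infty(S)$. Then the absolutely continuous function $s\mapsto\int_{D_s}\hat\chi\dd x$ vanishes a.e. on $\{m_1>0\}$. So does its derivative $-2\pi J\overline\chi$, and thus $m_1\overline\chi=0$. In the steady case, \eqref{T} says that $\cT\phi$ equals $\cA\phi-m_1\phi/s$ plus $m_1$ times a function of $s$. Hence
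\[
0=\langle\cT\phi,\chi\rangle=\langle\cA\phi,\chi\rangle-\langle m_1\phi/s,\chi\rangle\qquad\text{for all }\phi\in\cH .
\]
By \eqref{K1}, $m_1/s=JF_1'(h(s))$. Therefore $\hat\chi=G[F_1'(\Psi_1)\hat\chi]$, and $\chi=0$ by non-degeneracy.

The range of $\cT$ is closed and of finite codimension by Lemma \ref{aver}. We can thus choose $\cG$ so that $(\phi,g)\mapsto\cT\phi+\cM(gm_1)$ is onto the even part of $\cH'$. This property persists near $(K_1,m_1)$. By \eqref{modr}, Lemma \ref{inverse} (ii) applies with $r_j=D_mE\,(g_jm_1)$ for a basis $\{g_j\}$ of $\cG$. The error in \eqref{approx} is bilinear in $(E,f)$, so Theorem \ref{NM} gives the result.
\end{proof}

\subsection{A neutral mode}

The intervals $I_{\ell n}$ centered at $s_*$ are those with $n=-\ell n_0$. Let $\cC_*$ be the complement of the union of all the other intervals. We claim that for small $t>0$,
\begin{equation}\label{dens}
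|[s_*,s_*+t]\setminus\cC_*|\le Ct^2 .
\end{equation}
Indeed, $|ns_*+\ell\nu|=s_*|n+\ell n_0|\ge s_*$ for $n\ne-\ell n_0$. If $I_{\ell n}$ meets $[s_*,s_*+t]$, then $|n|\ge c\nu$, and we may assume that $\nu$ was chosen so large that $|n|^{-d}\le s_*/2$. It follows that $|n|\ge s_*/(2t)$. For each such $n$ there are at most $C|n|t$ values of $\ell$, and $\sum_{n\ge s_*/(2t)}nt\cdot n^{-3}\le Ct^2$.

For small $\delta>0$ we set
\[
\Sigma_\delta=\cC_*\cap[s_*+\delta^2,s_*+\delta],\qquad \mu_\delta=\frac{1_{\Sigma_\delta}}{|\log\delta|},\qquad \Sigma=(\cC\cap S)\cup\Sigma_\delta .
\]
The set $\Sigma$ satisfies \eqref{dio} for every $\ell_*$, with $c$ depending on $\delta$. By \eqref{dens},
\begin{equation}\label{layer}
\|\mu_\delta\|_\infty\to0,\qquad\int\frac{\mu_\delta(s)}{s-s_*}\dd s\to1\qquad\text{as }\delta\to0 .
\end{equation}
We consider the steady solutions $(K^\sigma,m^\sigma)=(K(\sigma\mu_\delta),m(\sigma\mu_\delta))$, $\sigma\ge0$, and the corresponding operators $\cT_\sigma$ for $\ell_*=1$.

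Let $\cH_\ell$, $\ell\ge0$, be the space of real even functions in $\cH$ which contain only the harmonics $\pm\ell$. Their Fourier coefficients are real, with $\phi_{-\ell,-n}=\phi_{\ell n}$. The operator $\cT_\sigma$ is block diagonal with respect to these spaces. For $\ell\ge1$ the last term of \eqref{T} vanishes, so $\cT_\sigma$ is symmetric on $\bigoplus_{\ell\ge1}\cH_\ell$. We denote its quadratic form on this space by $q_\sigma$.

\begin{lem}\label{mode}
There exists $\sigma_0>0$ such that for all small $\delta$ there are $\sigma_*\in(0,\sigma_0)$ and $\ell_*\ge1$ with the following property. The kernel of $\cT_{\sigma_*}$ in $\bigoplus_{j\ge1}\cH_{j\ell_*}$ is spanned by one function $\phi_*\ne0$, and $\partial_\sigma q_\sigma(\phi_*)<0$ at $\sigma=\sigma_*$.
\end{lem}

\begin{proof}
We use the norm $\|\phi\|$ associated with $K_1$. The form $q_0$ does not depend on $\delta$, and $q_0(\phi)\ge\|\phi\|^2/2$ by \eqref{av}, \eqref{small} and \eqref{nu}. Set
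\[
q^\sharp(\phi)=\sum_{\ell\ne0}|\phi_{\ell,-\ell n_0}(s_*)|^2 .
\]
On $\cH_\ell$ this form has rank one, and $q^\sharp(\phi)\le C\|\phi\|^2/\ell$ by \eqref{trace}. We choose $\sigma_0$ so that $q_0-\sigma_0q^\sharp$ takes a negative value on $\cH_1$.

The modes with $n\ne-\ell n_0$ contribute $O(\|\mu_\delta\|_\infty)\|\phi\|^2$ to $\langle B_{\mu_\delta}\phi,\phi\rangle$, by \eqref{av} and \eqref{small}. For $n=-\ell n_0$ the multiplier is $\mu_\delta/(s-s_*)$, and $|\phi_{\ell n}(s)-\phi_{\ell n}(s_*)|\le\delta^{1/2}\|\phi_{\ell n}'\|_{L^2}$ on $\Sigma_\delta$. By \eqref{layer}, the form of $B_{\mu_\delta}$ converges to $q^\sharp$ in norm. Moreover, $K^\sigma-K_1$, $g(\sigma\mu_\delta)$ and their derivatives in $\sigma$ tend to zero as $\delta\to0$. Hence, in the norm of quadratic forms and uniformly for $0\le\sigma\le\sigma_0$,
\begin{equation}\label{forms}
q_\sigma=q_0-\sigma q^\sharp+o(1),\qquad \partial_\sigma q_\sigma=-q^\sharp+o(1).
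\end{equation}

For small $\delta$, the form $q_{\sigma_0}$ takes a negative value on $\cH_1$. Let $\sigma_*\in(0,\sigma_0)$ be the first value at which $q_\sigma$ is not coercive on $\cH_1$. The operator $\cT_{\sigma_*}$ is non-negative on $\cH_1$, not invertible, and Fredholm of index zero, so it has a kernel in $\cH_1$. By \eqref{forms}, $q_{\sigma_*}$ is coercive on $\cH_\ell$ for all large $\ell$, and on a hyperplane in every $\cH_\ell$, $\ell\ge1$. Let $\ell_*$ be the largest $\ell$ for which there is a kernel in $\cH_\ell$. This kernel is spanned by one function $\phi_*$. Finally, \eqref{forms} gives
\[
\sigma_*\,\partial_\sigma q_\sigma(\phi_*)\big|_{\sigma=\sigma_*}=q_{\sigma_*}(\phi_*)-q_0(\phi_*)+o(1)\|\phi_*\|^2\le-\tfrac14\|\phi_*\|^2 .\qedhere
\]
\end{proof}

\subsection{Existence of breathers}

\begin{proof}[Proof of Theorem \ref{general}]
We fix a small $\delta$ and work with the integer $\ell_*$ of Lemma \ref{mode}. For small $\epsilon\in\mathbb{R}$ and $(k,g,\sigma)\in\cX\times\cG\times(0,\sigma_0)$, we set
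\[
\cE(\epsilon;k,g,\sigma)=\int_0^1DE(K^\sigma+t\epsilon k,\,m^\sigma+t\epsilon gm_1)(k,gm_1)\dd t\in\cY .
\]
This map is smooth tame, and $\epsilon\cE=E(K,m)$ for
\[
K=K^\sigma+\epsilon k,\qquad m=m^\sigma+\epsilon gm_1 .
\]
Let $k_*$ correspond to $\phi_*$ by Lemma \ref{inverse} (i). Then $\cE(0;k_*,0,\sigma_*)=0$. The derivative of $\cE$ in $(k,g,\sigma)$ is the left-hand side of \eqref{approx}, with $r_0=\partial_\sigma\cE$ and $r_j=D_mE\,(g_jm_1)$ for $j\ge1$.

We verify the assumption of Lemma \ref{inverse} (ii) at $(0;k_*,0,\sigma_*)$. By Lemma \ref{steady}, the range of $\cT_{\sigma_*}$ and the vectors $m\,b(r_j)$, $j\ge1$, span all even elements which are independent of $\varphi$. On the other harmonics, $\cT_{\sigma_*}$ is symmetric and Fredholm, so its range consists of the even elements which annihilate $\phi_*$. It remains to show that $m\,b(r_0)$ does not annihilate $\phi_*$. By \eqref{intertw} at $(K^\sigma,m^\sigma)$,
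\[
\cT_\sigma\phi^\sigma=-m^\sigma b\big(\cE(0;k_*,0,\sigma)\big)
\]
for a smooth curve $\phi^\sigma$ with $\phi^{\sigma_*}=\phi_*$. We differentiate at $\sigma_*$, where $\cE$ vanishes, and pair with $\phi_*$. This gives
\[
\langle m^{\sigma_*}b(r_0),\phi_*\rangle=-\partial_\sigma q_\sigma(\phi_*)\big|_{\sigma=\sigma_*}>0 .
\]

Thus Lemma \ref{inverse} (ii) applies. The error in \eqref{approx} is bilinear in $(\cE,f)$ because $E=\epsilon\cE$. By Theorem \ref{NM}, there is a smooth curve $(k(\epsilon),g(\epsilon),\sigma(\epsilon))$ through $(k_*,0,\sigma_*)$ on which $E(K,m)=0$. For small $\delta$ and $\epsilon$, the density $m$ is non-negative, and it vanishes outside $\Sigma$. Hence \eqref{omega} with $\varphi=\nu t$ defines a non-negative Lipschitz solution $\omega$ of period $T$, supported in a compact subset of $\{\Psi_0>0\}$.

We show that $\omega$ depends on time. Let $\omega^\sigma$ be the steady vorticity of $(K^\sigma,m^\sigma)$. As in the proof of \eqref{DE}, for each $\varphi$,
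\[
\epsilon^{-1}\big(\omega-\omega^{\sigma(\epsilon)}\big)\to-\Delta\hat\phi_*\quad\text{in }\mathcal{D}'(\HH)\quad\text{as }\epsilon\to0,
\]
since $\cA\phi_*=-m^{\sigma_*}k_*^N$. The limit is not identically zero and has mean zero in $\varphi$. Thus $\omega$ is a breather for small $\epsilon\ne0$.

Finally, let $\delta\to0$ and choose $\epsilon=\epsilon(\delta)\ne0$ so small that $K\to K_1$ in all norms of $\cX$ and $\epsilon g(\epsilon)\to0$. Then $m\to m_1$ in $L^\infty$ and $\omega\to F_1(\Psi_1)$ uniformly. By \eqref{twist},
\[
\nabla\omega\circ K=mJ^{-1}|K_\theta|^2N=-m\,\overline\tau\,|K_\theta|^2N\quad\text{a.e.},
\]
and $\overline\tau|K_\theta|^2N$ is uniformly Lipschitz. By \eqref{K1} and \eqref{twist} for $K_1$, the function $h'$ is Lipschitz, so $m_1\in Z$. By \eqref{union} and \eqref{gaps}, $\mu_\delta$ is bounded in $Z$. Hence $m$ and $\nabla\omega(t)$ are bounded in $Z$, uniformly in $\delta$ and $t$. Proposition \ref{conv} gives $\sup_t\|\omega(t)-F_1(\Psi_1)\|_*\to0$. Together with \eqref{nu}, this proves the theorem.
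\end{proof}

\section{Truncation of the Lamb dipole}

We flatten the vorticity of the Lamb dipole near its separatrix and near its center, and show that the period of the streamlines remains monotone. By scaling, we assume that $\lambda=1$ and $\max\Psi_L=1$. Then
\[
\Psi_L=f(r)\sin\vartheta\quad\text{for }r\le c_0,\qquad f=J_1/J_1(r_0),
\]
where $r_0=1.8411\ldots$ is the first positive zero of $J_1'$. We take $F_L(h)=\int_0^h1_{(0,1)}$ as the profile of the dipole. In the closed half disc, $\Psi_L$ has three critical points, all non-degenerate: the maximum $(0,r_0)$ and the saddles $(\pm c_0,0)$.

\subsection{Properties of the dipole}

The first property is known, cf. \cite{LSZ}.

\begin{prop}\label{nondeg}
The Lamb dipole is non-degenerate.
\end{prop}

\begin{proof}
An even solution of $\phi=G[1_{r<c_0}\phi]$ is a series in $\sin j\vartheta$ with $j$ odd. Each coefficient is $C^1$, and is a multiple of $J_j(r)$ for $r<c_0$ and of $r^{-j}$ for $r>c_0$. It can be non-zero only if $c_0J_j'(c_0)+jJ_j(c_0)=c_0J_{j-1}(c_0)$ vanishes. But $J_0(c_0)<0$, and for $j\ge3$ the first positive zero of $J_{j-1}$ exceeds $c_0$.
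\end{proof}

\begin{prop}\label{period}
The period $\Pi_L$ extends smoothly to $h=1$, and $\Pi_L'<0$ on $(0,1]$. With $\Pi_0=\Pi_L(1)$,
\begin{equation}\label{strict}
-\Pi_L'(1)>\frac{\Pi_0^2}{8\pi}.
\end{equation}
\end{prop}

\begin{proof}
The area of $\{\Psi_L>h\}$ is $\int 2r\arccos(h/f)\dd r$, taken over the interval around $r_0$ on which $f>h$. We set $r^2=r_0^2(1+\xi)$, $U(\xi)=1-f^2$ and $e=1-h^2$. Differentiating the area, we obtain
\[
\Pi_L=r_0^2\int_{U<e}\frac{\mathrm{d}\xi}{\sqrt{e-U(\xi)}},
\]
where $\xi$ ranges in $(-1,\xi_*)$, $\xi_*=c_0^2/r_0^2-1$. We use the convexity criterion of Chicone \cite{Chi} for $\Theta=U/(U')^2$.

As a function of $r^2$, $f^2$ is entire of order $1/2$ with only non-negative zeros. By the theorems of Hadamard, Rolle and Hurwitz, its derivative is a product of linear factors with non-negative zeros. The only zero below $c_0^2$ is $r_0^2$, and it is simple. Thus $U'(\xi)=c\,\xi\prod_j(1-\xi/\xi_j)$ with $c>0$ and $\xi_j\ge\xi_*$, and
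\[
\Theta(\xi)=\frac1c\int_0^1t\prod_j\frac{1-t\xi/\xi_j}{(1-\xi/\xi_j)^2}\dd t .
\]
The logarithm of the $j$-th factor has second derivative $2(\xi_j-\xi)^{-2}-(\xi_j/t-\xi)^{-2}>0$. Hence $\Theta''>0$.

We regard $\xi$ as a function of $y=\mathrm{sgn}(\xi)\sqrt U$. Then $\xi'=2\sqrt\Theta$ and $\xi'''=2\Theta''\xi'>0$. We have $\Pi_L=r_0^2\int_{-\pi/2}^{\pi/2}\xi'(\sqrt e\sin t)\dd t$, which is analytic in $e$, and an integration by parts gives
\[
\frac{\mathrm{d}\Pi_L}{\mathrm{d}e}=\frac{r_0^2}2\int_{-\pi/2}^{\pi/2}\xi'''(\sqrt e\sin t)\cos^2t\dd t>0 .
\]
This proves the monotonicity. At $e=0$ we find $\Pi_0=2\pi r_0^2\sqrt{\Theta(0)}$ and $-\Pi_L'(1)=\Pi_0\Theta''(0)$.

Set $w=r_0^2-1$. Bessel's equation reads $4(1+\xi)^2f_{\xi\xi}+4(1+\xi)f_\xi+(w+(w+1)\xi)f=0$, with $f=1$ and $f_\xi=0$ at $\xi=0$. It gives $U=U_2\xi^2+U_3\xi^3+U_4\xi^4+\cdots$ with
\[
U_2=\frac w4,\qquad U_3=-\frac{2w-1}{12},\qquad U_4=-\frac{w^2-6w+5}{48}.
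\]
Therefore
\[
\frac{\Theta''(0)}2=\frac{15U_3^2}{16U_2^3}-\frac{3U_4}{4U_2^2}=\frac14+\frac1{6w}-\frac5{12w^2}+\frac5{12w^3},\qquad \frac{\Pi_0}{16\pi}=\frac{w+1}{8\sqrt w}.
\]
Since $1.84<r_0<1.842$, we have $2.385<w<2.393$. The first quantity exceeds $0.25+0.0696-0.0733+0.0304>0.276$. The second is less than $3.393/(8\cdot1.544)<0.275$. This proves \eqref{strict}.
\end{proof}

\subsection{The truncated dipole}

\begin{proof}[Proof of Theorem \ref{trunc}]
For small $\delta>0$ we set $F(h)=\int_0^h1_{(\delta^2,1-\delta)}$. By Proposition \ref{nondeg} and Lemma \ref{persist}, there is a non-degenerate pair $(F,\Psi)$ such that $\phi=\Psi-\Psi_L$ is bounded in $C^{2,1/2}$ and tends to zero in $C^2$ as $\delta\to0$. Since $\|(F-F_L)(\Psi_L)\|_{L^q}\le C\delta^{1+1/q}$, \eqref{pers} gives
\begin{equation}\label{phi}
\|\phi\|_{C^1}\le C\delta^{4/3},\qquad\|\phi\|_{L^\infty}\le C\delta^{7/4}.
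\end{equation}
In particular, $\max\Psi>1-\delta$. As $\phi/x_2\to0$ uniformly, $\{\Psi>0\}\subset B(0,c_0+o(1))$. Near the closed half disc, $\Psi$ has exactly three critical points. Two of them lie on $\partial\HH$, because the simple zeros of $\partial_2\Psi_L(\cdot,0)$ persist. So there is only one critical point in $\{\Psi>0\}$.

For $0<h<\max\Psi$ we have
\begin{equation}\label{circ}
\oint_{\Psi=h}|\nabla\Psi|\dd l=\int_{\Psi>h}F(\Psi)\dd x\le C .
\end{equation}
Hence $\nabla F(\Psi)=1_{\{\delta^2<\Psi<1-\delta\}}\nabla\Psi$ is bounded in $L^\infty\cap BV$, and $\|F(\Psi)-\omega_L\|_*\to0$ by Proposition \ref{conv}.

It remains to prove that $\Pi'<0$ on $(0,1-\delta]$. On any fixed compact subinterval of $(0,1)$, this follows for small $\delta$ from \eqref{dPi} and Proposition \ref{period}. We treat the two ends with constants independent of $\delta$.

\medskip
\noindent
Case 1. \emph{Near the separatrix.}
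Let $X$ be the position relative to one of the saddles. At the saddle, $\partial_1^2\Psi=\Delta\Psi=0$, and $\kappa=\partial_1\partial_2\Psi$ is bounded away from zero. Thus $\Psi=\kappa X_1X_2+O(|X|^{5/2})$, and this expansion can be differentiated twice. In a fixed small ball around the saddle,
\[
\mathrm{div}\Big(\frac{\nabla\Psi}{|\nabla\Psi|^2}\Big)=-\frac{4\Psi}{\kappa^2|X|^4}+O(|X|^{-3/2}),\qquad \frac{\mathrm{d}^2}{\mathrm{d}t^2}|X|^2\ge\kappa^2|X|^2,
\]
the second relation holding along particle paths. Consider a passage of the curve $\{\Psi=h\}$ through the ball. At the time $t_0$ of closest approach, $X\cdot\dot X=0$, so $X_1^2-X_2^2=O(|X|^{5/2})$ and $|X(t_0)|^2$ is comparable to $h$. Hence $|X|^2\ge ch\cosh\kappa(t-t_0)$ during the passage, and $|X|^2\le Ch$ for $|t-t_0|\le1$.

The measure in \eqref{dPi} is $\mathrm{d}t$. For small $h$, each passage therefore contributes at most $-c/h+Ch^{-3/4}$ to $\Pi'(h)$, and there is at least one passage. Outside the two balls $|\nabla\Psi|\ge c$, and the contribution is bounded by \eqref{circ}. Thus $\Pi'(h)<0$ for $0<h\le h_0$, with $h_0$ independent of $\delta$.

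\medskip
\noindent
Case 2. \emph{Near the center.}
Let $X=x-(0,r_0)$, and let $Q(X)$ be the quadratic part of $1-\Psi_L$. The ellipse $\{Q<\rho\}$ has area $\Pi_0\rho$. In a fixed ball around $X=0$,
\[
-\Delta\phi=\phi-\delta^2-(\delta-Q)_++g,\qquad g=(\delta-Q)_+-(\Psi-1+\delta)_+ .
\]
By \eqref{phi}, $g$ is supported in $|X|\le C\delta^{1/2}$, is uniformly Lipschitz, and satisfies $|g|\le C\delta^{3/2}$. Its logarithmic potential is $O(\delta^2)$ in $C^1$ and $O(\delta^{3/2}|\log\delta|)$ in $C^2$ on this ball. We set
\[
\phi_0=\frac1{2\pi}\log|\cdot|*(\delta-Q)_+ .
\]
Up to an additive constant of size $O(\delta^2|\log\delta|)$, $\phi_0=\delta^2\Phi(X/\delta^{1/2})$ for a fixed $\Phi\in C^2$ with $|\nabla^j\Phi(X)|\le C(1+|X|)^{-j}$, $j=1,2$. Interior elliptic estimates and \eqref{phi} give, in a smaller fixed ball,
\begin{equation}\label{phi1}
|\nabla(\phi-\phi_0)|\le C\delta^{7/4},\qquad|\nabla^2(\phi-\phi_0)|\le C\delta^{4/3}.
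\end{equation}

By the Morse lemma, there are smooth coordinates $y=\sqrt\rho\,(\cos\theta,\sin\theta)$ in which $\Psi_L=1-\rho$ and $\mathrm{d}x=j(y)\dd\rho\dd\theta/2\pi$, with $j$ smooth and $j(0)=\Pi_0$. Let $\delta\le H\le H_0$, with $H_0$ small and fixed. The curve $\{\Psi=1-H\}$ is given by $\rho-\phi=H$. On it, $\rho=H+O(\delta^{7/4})$ and $\phi_\rho=O(\delta^{5/6})$. Differentiating the enclosed area twice in $H$, we obtain
\begin{equation}\label{area}
-\Pi'(1-H)=\frac1{2\pi}\int_0^{2\pi}\Big(\frac{j_\rho}{(1-\phi_\rho)^2}+\frac{j\,\phi_{\rho\rho}}{(1-\phi_\rho)^3}\Big)\dd\theta .
\end{equation}
Since $j_\rho=O(\rho^{-1/2})$ and $j_{\rho\rho}=O(\rho^{-3/2})$, the first term contributes $-\Pi_L'(1-H)+O(\delta^{1/4})$.

In the second term, \eqref{phi1} allows us to replace $\phi_{\rho\rho}$ by $\partial_\rho^2\phi_0$, with an error $O(\delta^{1/4})$. We may then replace $\rho$ by $H$, the factor $j(1-\phi_\rho)^{-3}$ by $\Pi_0$, and the Morse coordinates by their linear part, with an error $o(1)$ uniformly in $H$. For bounded $H/\delta$ this follows from the scaling of $\phi_0$ and the continuity of $\nabla^2\Phi$. For large $H/\delta$ both expressions are $O(\delta^2/H^2)$.

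In complex notation, the ellipse $\{Q=\rho\}$ is parametrized by $X=\sqrt\rho\,(a_+e^{i\theta}+a_-e^{-i\theta})$ with $|a_+|>|a_-|$. If $X'$ lies inside it, both roots of $z\mapsto\sqrt\rho\,(a_+z^2+a_-)-X'z$ lie in the unit disc by the argument principle. By Jensen's formula, the mean of $\log|X-X'|$ over $\theta$ is $\log(|a_+|\sqrt\rho)$. The function $(\delta-Q)_+$ has integral $\Pi_0\delta^2/2$. Hence for $\rho\ge\delta$ the mean of $\phi_0$ over the ellipse is $(\Pi_0\delta^2/8\pi)\log\rho$ plus a constant, and \eqref{area} becomes
\[
-\Pi'(1-H)=-\Pi_L'(1-H)-\frac{\Pi_0^2}{8\pi}\frac{\delta^2}{H^2}+o(1),\qquad\delta\le H\le H_0 .
\]
By \eqref{strict}, the right-hand side is positive if first $H_0$ and then $\delta$ are chosen small. Thus $(F,\Psi)$ is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The breather is given by Theorems \ref{trunc} and \ref{general}. Suppose that $\zeta(\cdot+y(t),t)\to\omega_\infty\ne0$ in $\mathcal{D}'(\HH)$. Along the times $t_0+jT$, $j\to\infty$, these functions are horizontal translates of $\omega(t_0)$. The translations are bounded because $\omega_\infty\ne0$. Hence $\omega(t_0)$ is a horizontal translate of $\omega_\infty$ for every $t_0$. It follows that
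\[
\frac{\mathrm{d}}{\mathrm{d}t}\int_{\HH}x_1\omega\dd x=\int_{\HH}(\partial_2G\omega-W)\,\omega\dd x
\]
is independent of $t$, and it is zero by periodicity. The translates $\omega(t)$ therefore have the same center of mass, so they coincide. This contradicts $\partial_t\omega\not\equiv0$.
\end{proof}

\end{document}
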